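\documentclass{amsart}
\usepackage[margin=1.3in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand\C{\mathbb{C}}
\newcommand\F{\mathbb{F}}
\newcommand\EE{\mathbb{E}}
\newcommand\Ws{\mathrm{W}^*}
\newcommand\tM{\widetilde{M}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclarePairedDelimiter{\norm}{\lVert}{\rVert}
\DeclarePairedDelimiter{\ip}{\langle}{\rangle}
\newcommand{\av}[1]{\norm{#1}_{\mathrm{av}}}

\begin{document}

\title[Free Transport without Convexity]{Transport, Embedding, and Absorption without Convexity in Free Probability}
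\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X = (X_1,\dots,X_m)$, $m \geq 2$, be self-adjoint non-commutative random variables with finite non-microstates free entropy. We show that $\Ws(X)$ contains a free semicircular $m$-tuple which witnesses the Talagrand inequality for $X$, and we prove a conditional version of this statement. In particular, $\Ws(X)$ contains $L(\F_2)$. The same method embeds $L(\F_2)$ into $L(\Gamma)$ for every finitely generated icc group $\Gamma$ with positive first $\ell^2$-Betti number, including torsion groups. This solves the $\mathrm{II}_1$ factor version of von Neumann's problem for both classes. When $X$ satisfies the Dyson--Schwinger equation for an arbitrary polynomial potential, or is a $q$-Gaussian tuple with $|q|<1$, we show moreover that $\Ws(X) \cong \Ws(X) * L(\F_\infty)$.
\end{abstract}

\maketitle

\section{Introduction}

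\subsection{Motivation}

A transport from a tuple $X$ to the semicircular law is a free semicircular family inside $\Ws(X)$. Guionnet and Shlyakhtenko constructed transport for free Gibbs laws with nearly quadratic potentials \cite{GS14}, and convex potentials were treated in \cite{DGS21}. Jekel \cite{Jek22} obtained conditional and triangular transport for uniformly convex and semi-concave potentials. He showed that the cost of his maps is bounded by the relative free entropy, and he deduced free product decompositions of $\Ws(X)$.

Convexity is essential to those proofs, but the entropy bound makes sense for every law. One would like to know whether finite entropy by itself produces free independence. The analogous statements in ergodic theory are true. Positive entropy gives a Bernoulli factor \cite{Sin64,Sew20}, and for a single ergodic transformation one can split off such a factor \cite{Aus18}. Free entropy, on the other hand, has mostly been used to exclude structure, such as Cartan subalgebras \cite{Voi96} or a nontrivial center \cite{Dab10}.

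The question is also a case of von Neumann's problem for $\mathrm{II}_1$ factors, which asks whether every non-amenable $\mathrm{II}_1$ factor contains $L(\F_2)$; see \cite{Ioa18}. The theorem of Gaboriau and Lyons \cite{GL09} gives a positive answer for certain wreath products. Peterson and Thom \cite{PT11} found free subgroups in torsion-free groups with $\beta_1^{(2)}>0$, assuming a form of the Atiyah conjecture, but there are torsion groups with $\beta_1^{(2)}>0$ \cite{Osi09}. To our knowledge, the problem was open for general groups with $\beta_1^{(2)}>0$, and also under the assumption of finite free Fisher information.

\subsection{Summary of Main Results}

Let $M$ be a $\mathrm{II}_1$ factor generated by a subalgebra $B$ and a self-adjoint $m$-tuple $X$. We prove the following.
\begin{enumerate}[(1)]
\item If $\chi^*(X|B) > -\infty$, then $M$ contains a free semicircular $m$-tuple $s$, free from $B$, with
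\[
\norm{s - X}_2^2 \leq \norm{X}_2^2 + m \log 2\pi - 2\chi^*(X|B).
\]
See Theorem \ref{thm:transport}. When $B = \C$ and $m \geq 2$, the assumption that $M$ is a $\mathrm{II}_1$ factor is automatic.
\item If $\chi^*(X|B)>-\infty$, or if the free Stein dimension of $X$ over $B$ exceeds $1$, then the inclusion of $B$ extends to an embedding $B * L(\F_\infty) \to M$. See Theorem \ref{thm:embedding}.
\item If $\Gamma$ is a finitely generated icc group with $\beta_1^{(2)}(\Gamma) > 0$, then $L(\Gamma)$ contains $L(\F_\infty)$. See Corollary \ref{cor:groups}.
\item If the conjugate variables of $X$ over $B$ are given by convergent power series, then there is an isomorphism $M \to M * L(\F_\infty)$ fixing $B$. See Theorem \ref{thm:absorption}. This covers all free Gibbs laws with polynomial potential and all $q$-Gaussian tuples, for $m \geq 2$.
\end{enumerate}

\subsection{Notation and Background}

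All $\Ws$-algebras are tracial with separable predual, and all embeddings preserve the trace. We write $P \vee x$ for the $\Ws$-algebra generated by $P$ and $x$, and $E_P$ for the conditional expectation onto $P$. We set $\dist(a,P) = \norm{a - E_P a}_2$. For a tuple, $\norm{x}_2^2 = \sum_j \norm{x_j}_2^2$ and $\norm{x}_\infty = \max_j \norm{x_j}$. A \emph{semicircular family} always consists of free standard semicircular variables.

Let $B\ip{x}$ be the algebra of formal polynomials in $x_1,\dots,x_m$ with coefficients in $B$, and let $\partial p = (\partial_1 p,\dots,\partial_m p)$ be the row of free difference quotients. A \emph{score} for $X$ over $B$ is a tuple $\xi$ in $L^2$ of the ambient algebra such that
\[
\tau(\xi_j p(X)) = \tau \otimes \tau(\partial_j p(X)) \qquad \text{for } p \in B\ip{x}.
\]
All scores have the same projection onto $L^2(B \vee X)$, called the tuple of \emph{conjugate variables}. Its squared norm is $\Phi^*(X|B)$. Following Voiculescu \cite{Voi98},
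\[
\chi^*(X|B) = \frac12 \int_0^\infty \Bigl( \frac{m}{1+t} - \Phi^*(X + t^{1/2}\sigma \,|\, B) \Bigr)\,dt + \frac m2 \log 2\pi e,
\]
where $\sigma$ is a semicircular tuple free from $B \vee X$. We abbreviate
\[
\mathcal{H}(X|B) = \norm{X}_2^2 + m\log 2\pi - 2\chi^*(X|B).
\]

\subsection{Main Results on Transport and Embedding}

Result (1) gives the conditional transport and the cost estimate of \cite[\S 8]{Jek22} without any potential or matrix model. One cannot also require $s$ and $B$ to generate $M$. Indeed, there are tuples without matrix approximations \cite{JNVWY}, and a small semicircular perturbation of such a tuple has finite Fisher information and still has no matrix approximations. Even when $\chi$ is finite, it can differ from $\chi^*$ \cite{OAI26b}; see also \cite{Jek26}. We therefore work directly with operators.

Dabrowski \cite{Dab14} proved the Talagrand inequality for $\chi^*$ with the semicircular family lying in an extension of $M$. In \S\ref{sec:approx}, we place that family in an algebra generated by noisy copies $X + S(t)$ of $X$ and auxiliary free noise. The main task is then to remove the noise. For this we show that $M$ contains elements close to an \emph{exact} semicircular variable which is free from all observations of $X$ at a given noise level. We substitute these variables for the noise and repeat at finer and finer levels. The scheme is modeled on Ornstein's approach to Sinai's theorem \cite{Orn70}.

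The required elements of $M$ are built from long random words in the unitaries $e^{i\theta X_j}$. A word of length $L$ detects fluctuations of $X$ of size $L^{-1/2}$, and finite entropy makes these fluctuations nearly semicircular at many scales. We then add the contributions of many well-separated scales.

The use of a cocycle to magnify a small perturbation comes from OpenAI's proof that the free group factors are isomorphic \cite{OAI26a}; see also \cite{Shl26}. Our generators need not be free, so we estimate the words by the Markov type methods of \cite{Bal92,NP08}. The summation over scales is related to the martingale central limit theorem of \cite{EMZ20}.

\subsection{Main Results on Absorption}

For convex potentials, \cite{Jek22} splits a free group factor off $\Ws(X)$. Result (4) shows that such a splitting exists for every polynomial potential. For the quadratic potential it recovers $L(\F_m) \cong L(\F_\infty)$ from \cite{OAI26a}. As in Shlyakhtenko's treatment of that theorem and its $\mathrm{C}^*$-version \cite{Shl26}, we use a trace-preserving flow and his approximation criterion for isomorphisms.

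We do not settle von Neumann's problem for arbitrary non-amenable factors. We also do not know whether (4) holds under the weaker hypotheses of (2).

\subsection{Outline}

\S\ref{sec:background} collects standard facts, and \S\ref{sec:approx} constructs semicircular approximations using free noise. \S\ref{sec:words} estimates random words, and \S\ref{sec:blocks} turns them into semicircular variables. \S\ref{sec:transport} proves the embedding and transport theorems, \S\ref{sec:absorption} proves absorption, and \S\ref{sec:applications} gives applications.

\section{Semicircular Families and Divergences} \label{sec:background}

Let $P^e = P \overline{\otimes} P^{\mathrm{op}}$, with trace $\tau^e$. We write $(a \otimes b) \# x = axb$, and let matrices of tensors act on tuples by $(A \# x)_j = \sum_l A_{jl} \# x_l$. For matrices over $P^e$, we put $\Tr A = \sum_j \tau^e(A_{jj})$ and $\norm{A}_2^2 = \Tr(A^*A)$.

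The formula $J(a \otimes b) = b^* \otimes a^*$ defines a conjugate-linear $*$-automorphism of $P^e$, which we apply to matrices entrywise. We call $A$ \emph{real} if $JA = A$. Realness is preserved by products, adjoints, real-valued functional calculus, and the expectations $E_{P_0^e}$ for $P_0 \subseteq P$.

\begin{lemma} \label{lem:semi}
Let $\sigma$ be a semicircular tuple free from $P$. The map $A \mapsto A \# \sigma$ extends to an isometry on matrices over $L^2(P^e)$, and $(A\#\sigma)^* = (JA)\#\sigma$. Moreover:
\begin{enumerate}[(1)]
\item If $A$ is bounded and real, then $\norm{A \# \sigma}_\infty \leq 2\norm{A}$, and the joint law of $A \# \sigma$ with $P$ depends only on $AA^*$.
\item If also $AA^* = 1$, then $A \# \sigma$ is a semicircular tuple free from $P$, and $A' \# (A \# \sigma) = (A'A) \# \sigma$. If $A$ is real and unitary, then $P \vee (A\#\sigma) = P \vee \sigma$.
\item For $P_0 \subseteq P$, we have $E_{P_0 \vee \sigma}(A \# \sigma) = (E_{P_0^e} A) \# \sigma$.
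\end{enumerate}
\end{lemma}

\begin{proof}
For algebraic tensors, the isometry and (3) follow from freeness. For real algebraic $A$, the tuple $y = A\#\sigma$ is a $P$-valued semicircular system \cite{Shl99} with covariance determined by $\tau(y_j a y_l b) = \tau^e((a \otimes b)(AA^*)_{lj})$. This description and the norm bound pass to bounded $A$ by Kaplansky's theorem. They imply (1) and (2).
\end{proof}

Let $B \vee Y \subseteq W$, and let $V \in L^2(W^e)^m$ be a column. We say that $\zeta \in L^2(W)$ is a \emph{divergence} of $V$ at $Y$ over $B$ if
\[
\tau(\zeta\, p(Y)) = \tau^e(\partial p(Y)\, V) \qquad \text{for } p \in B\ip{x}.
\]
For a matrix $V$, divergences are taken column by column. Thus a score is a divergence of the identity matrix. By Kaplansky's theorem, it suffices to test coefficients from a weakly dense $*$-subalgebra of $B$.

\begin{lemma} \label{lem:div} ~
\begin{enumerate}[(1)]
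\item In this situation, if $R$ is free from $W$, then $\zeta$ is also a divergence of $V$ at $Y$ over $B \vee R$.
\item If $\sigma$ is a semicircular tuple free from $P$, then each $V \in L^2(P^e)^m$ has a divergence at $\sigma$ over $P$ of norm $\norm{V}_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) This is the argument of \cite[\S 3]{Voi98}. It suffices to consider $p = p_0 r_1 p_1 \cdots r_k p_k$ with $k \geq 1$, where the $r_i \in R$ are centered, $p_i \in B\ip{x}$, and $\tau(p_i(Y)) = 0$ for $0<i<k$. Both sides then vanish by freeness.

(2) If $V$ has the single nonzero entry $a \otimes b$ in position $j$, then $b\sigma_j a$ is a divergence. This assignment extends to an isometry.
\end{proof}

\section{Semicircular Approximation in a Free Product} \label{sec:approx}

The next lemma is a form of Dabrowski's Talagrand inequality \cite{Dab14} which records where the semicircular family lies. The proof uses the F\"ollmer process, as in \cite{Leh13}, and a free L\'evy-type argument; compare \cite{BCG03}.

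Let $Y$ be a self-adjoint $m$-tuple, $S$ an $m$-dimensional free Brownian motion, and $\sigma'$ a semicircular $m$-tuple. Assume that $P \vee Y$, $S$, and $\sigma'$ are free. Let $\xi_t$ be the conjugate variables of $Y(t) = Y + S(t)$ over $P$, and put
\[
\mathcal{F}_t = P \vee \{Y(r): r \geq t\}, \qquad v_t = Y(t) - (1+t)\xi_t, \qquad d\nu(t) = \frac{dt}{(1+t)^2}.
\]
Note that $\nu$ is a probability measure on $(0,\infty)$.

\begin{lemma} \label{lem:innovation}
For $t > 0$, the tuple
\[
s_t = \frac{Y(t)}{1+t} - \int_t^\infty v_r\,d\nu(r) + \Bigl(\frac{t}{1+t}\Bigr)^{1/2} \sigma'
\]
lies in $\mathcal{F}_t \vee \sigma'$, is semicircular, and is free from $P$. We have $\int \norm{v_t}_2^2\,d\nu(t) = \mathcal{H}(Y|P)$. If $Y$ has a score $\xi$ over $P$, then $\limsup_{t \to 0} \norm{Y - s_t}_2 \leq \norm{Y - \xi}_2$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:div}, both $\xi_t$ and $S(t)/t$ are scores for $Y(t)$ over the algebra generated by $P$ and the increments of $S$ after time $t$. Hence $t\xi_t = E_{\mathcal{F}_t} S(t)$, that is, $E_{\mathcal{F}_t} Y = Y(t) - t\xi_t$.

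If $Y$ has a score $\xi$, we may project it onto $L^2(P \vee Y)$. The same reasoning then gives $\xi_t = E_{\mathcal{F}_t}\xi$. Thus $v_t = E_{\mathcal{F}_t}(Y - \xi)$, which proves the last claim. Also, since $\ip{\xi_t, Y(t)} = m$,
\[
\frac{\norm{v_t}_2^2}{(1+t)^2} = \norm{\xi_t}_2^2 - \frac{m}{1+t} + \frac{\norm{Y}_2^2 - m}{(1+t)^2}.
\]
Integration gives the formula for $\mathcal{H}(Y|P)$.

To find the law of $s_t$, invert time. The process $W_\gamma = \gamma S(1/\gamma)$ is a free Brownian motion. Put
\[
Z_\gamma = \gamma Y + W_\gamma, \qquad \mathcal{G}_\gamma = \mathcal{F}_{1/\gamma}, \qquad y_\gamma = E_{\mathcal{G}_\gamma} Y, \qquad u_\gamma = (1+\gamma) y_\gamma - Z_\gamma = v_{1/\gamma},
\]
with $\mathcal{G}_0 = P$. Since $E_{\mathcal{G}_\gamma} Z_{\gamma+h} = Z_\gamma + h y_\gamma$, the process $u$ is a martingale. Therefore so is
\[
I_\gamma = \frac{Z_\gamma}{1+\gamma} - \int_0^\gamma \frac{u_r\,dr}{(1+r)^2} = y_\gamma - \frac{u_\gamma}{1+\gamma} - \int_0^\gamma \frac{u_r\,dr}{(1+r)^2}.
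\]
We have $s_{1/\gamma} = I_\gamma + (1+\gamma)^{-1/2}\sigma'$.

Fix $p \in P\ip{x}$ and let $\phi(\gamma) = \tau(p(I_\gamma + (1+\gamma)^{-1/2}\sigma'))$. Set
\[
A = I_\gamma + \frac{\sigma'}{(1+\gamma+h)^{1/2}}, \qquad \Delta = I_{\gamma+h} - I_\gamma, \qquad \Delta' = \frac{W_{\gamma+h} - W_\gamma}{((1+\gamma)(1+\gamma+h))^{1/2}}.
\]
Then $\phi(\gamma+h) = \tau(p(A+\Delta))$ and $\phi(\gamma) = \tau(p(A+\Delta'))$. Both $\Delta$ and $\Delta'$ are orthogonal to $\mathcal{G}_\gamma \vee \sigma'$, so the linear terms in the expansions at $A$ vanish. In operator norm, $\Delta' = O(h^{1/2})$ and $\Delta - \Delta' = O(h)$, locally uniformly in $\gamma \geq 0$. Hence $\phi(\gamma+h) - \phi(\gamma) = O(h^{3/2})$. So $\phi$ is constant and equal to $\phi(0) = \tau(p(\sigma'))$.
\end{proof}

\section{Random Words} \label{sec:words}

The following assumption is in force throughout \S\ref{sec:words} and \S\ref{sec:blocks}.

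\begin{assumption} \label{ass:main}
The algebra $M = B \vee X$ is a $\mathrm{II}_1$ factor, $\Lambda$ is a finite group of unitaries in $B$, and $Q \in M_m(M^e)$ is a real projection with
\[
\Tr Q > \frac{1}{|\Lambda|} \sum_{b \in \Lambda} |\tau(b)|^2.
\]
\end{assumption}

If $\Tr Q > 1$, we can take $\Lambda$ trivial. A suitable $\Lambda$ also exists whenever $Q$ is the identity. Indeed, if $m = 1$, then $B \neq \C$, and we can take $\Lambda = \{1, 2p-1\}$ for a nontrivial projection $p \in B$.

Fix $\theta \in (0,1]$ with $\theta \norm{X}_\infty < \pi$. A \emph{random letter} is the function
\[
z(x) = b\, e^{\pm i\theta x_j}\, b',
\]
where $b, b' \in \Lambda$, the sign, and the index $j$ are independent and uniform. Its distribution is invariant under inversion. Let $w = z_1 \cdots z_L$ be a product of $L$ independent letters. We write $\EE$ for the average over $w$, and $\av{a} = (\EE \norm{a}_2^2)^{1/2}$.

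Words are differentiated using the Leibniz rule and
\[
\partial_j e^{i\theta x_j} = i\theta \int_0^1 e^{ir\theta x_j} \otimes e^{i(1-r)\theta x_j}\,dr.
\]
For a fixed word, $\partial w$ is Lipschitz in operator norm, and $w(x+y) = w(x) + \partial w(x) \# y + O(\norm{y}_\infty^2)$. At a fixed point $x$, the row $\kappa(w) = (1 \otimes w^*)\partial w$ satisfies the cocycle identity
\[
\kappa(ww') = \kappa(w) + \pi(w)\kappa(w'), \qquad \text{where } \pi(w) = w \otimes w^*.
\]

\subsection{Upper Bounds}

\begin{lemma} \label{lem:upper}
For self-adjoint tuples $x$, $x'$ in any tracial algebra containing $B$,
\[
\av{w(x) - w(x')} \leq L^{1/2} \norm{x - x'}_2, \qquad \EE \norm{\partial_j w(x)}_4^4 \leq C_0 L^2,
\]
where $C_0$ is a universal constant.
\end{lemma}

\begin{proof}
The operator $\Pi v = \EE[z(x)\, v\, z(x')^*]$ is a self-adjoint contraction on $L^2$, and
\begin{equation} \label{eq:markov}
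\av{w(x) - w(x')}^2 = 2\ip{(1 - \Pi^L)1, 1}.
\end{equation}
We have $1 - \lambda^L \leq L(1-\lambda)$ on $[-1,1]$, and each letter is $1$-Lipschitz for $\norm{\cdot}_2$. This gives the first estimate.

For the second, work with the $j$th entry of $\kappa$. Let $w_k = z_1 \cdots z_k$ and $h = \EE \kappa(z)$. Put
\[
d_k = \pi(w_{k-1})(\kappa(z_k) - h), \qquad d_k' = \pi(w_k)(\kappa(z_k^{-1}) - h).
\]
The increment $\kappa(w_k) - \kappa(w_{k-1})$ equals both $d_k + \pi(w_{k-1})h$ and $-d_k' - \pi(w_k)h$. Therefore
\[
2\kappa(w) = \sum_k d_k - \sum_k d_k' + h - \pi(w)h.
\]
Reversing and inverting the letters shows that $\pi(w)^{-1}\sum_k d_k'$ has the same distribution as $\sum_k d_k$.

The partial sums $D_k = d_1 + \dots + d_k$ form a martingale with increments of operator norm at most $2$, so $\EE\norm{D_k}_2^2 \leq 4k$. In the expansion of $\EE\,\tau^e(|D_k + d_{k+1}|^4)$, the terms linear in $d_{k+1}$ vanish, and the higher terms are $O(1 + \EE\norm{D_k}_2^2)$. Summing over $k$ gives $\EE\norm{D_L}_4^4 = O(L^2)$.
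\end{proof}

\subsection{A Lower Bound}

The next lemma is the only place where the inequality in Assumption \ref{ass:main} is used.

\begin{lemma} \label{lem:lower}
Let $\sigma$ be a semicircular tuple free from $M$. There is $c > 0$ such that for all sufficiently large $L$,
\[
\av{w(X) - E_M\, w(X + L^{-1/2} Q \# \sigma)} \geq c.
\]
\end{lemma}

\begin{proof}
Evaluate $\kappa$ at $X$. For $z = b e^{\pm i\theta x_j} b'$, the only nonzero entry of $\kappa(z)$ is
\[
\pm i\theta\, (b \otimes b^*) \int_0^1 e^{\pm ir\theta X_j} \otimes e^{\mp ir\theta X_j}\,dr.
\]
It is invertible by the choice of $\theta$, and $J\kappa(z) = -\kappa(z)$.

The left support of the row $h = \EE\kappa(z)$ lies under the projection $|\Lambda|^{-1}\sum_b b \otimes b^*$, whose trace is less than $\Tr Q$. The right support $q \in M_m(M^e)$ of $h$ is therefore a real projection with $\Tr q < \Tr Q$. Hence $Q_0 = Q \wedge (1-q)$ is a nonzero real projection with $hQ_0 = 0$.

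Put $X^+ = X + L^{-1/2} Q\#\sigma$ and $X^- = X + L^{-1/2}(Q - 2Q_0)\#\sigma$. Since $(Q-2Q_0)^2 = Q$, these tuples have the same joint law with $M$. In operator norm,
\[
z(X^+) z(X^-)^* = 1 + 2L^{-1/2} (\kappa(z)Q_0) \# \sigma + O(L^{-1}).
\]
Let $\Pi$ be the operator from the previous proof for the pair $(X^+,X^-)$. Let $\mu_L$ be the spectral measure of $L(1-\Pi)$ at the vector $1$.

Because $hQ_0 = 0$, we have $\norm{(1-\Pi)1}_2 = O(L^{-1})$, so the second moments of $\mu_L$ are bounded. The mean of $\mu_L$ is
\[
\tfrac{L}{2}\, \EE \norm{z(X^+) - z(X^-)}_2^2 \longrightarrow 2\, \EE\norm{\kappa(z)Q_0}_2^2 > 0.
\]
Consequently, some fixed compact interval in $(0,\infty)$ has $\mu_L$-measure bounded below for large $L$. By \eqref{eq:markov},
\[
\av{w(X^+) - w(X^-)}^2 = 2\int \bigl(1 - (1 - \lambda/L)^L\bigr)\,d\mu_L(\lambda).
\]
The integrand is nonnegative, so this quantity is bounded below. By the triangle inequality and the equality of laws, so is $\av{w(X^+) - w(X)}$. Finally, since $w$ takes unitary values,
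\begin{align*}
\av{w(X^+) - w(X)}^2 &= 2\re \EE \ip{w(X), w(X) - E_M w(X^+)} \\
&\leq 2\av{w(X) - E_M w(X^+)}. \qedhere
\end{align*}
\end{proof}

\section{Semicircular Martingales} \label{sec:blocks}

In this section we work in $\tM = M * L(\F_\infty)$. Suppose that, at arbitrarily small scales, $X$ is nearly the sum of a tuple and free semicircular noise. From each scale we will obtain a martingale whose final value is close to $M$. We then combine these martingales into a semicircular variable.

\subsection{Blocks}

\begin{definition}
A \emph{block over $P$} is an expression $G = \sum_{i=1}^n U_i \# \sigma_i$, where $(\sigma_1,\dots,\sigma_n)$ is a semicircular family free from $P$, and $U_i$ is a real element of $(P \vee \sigma_1 \vee \dots \vee \sigma_{i-1})^e$. We call $(\sigma_i)$ the \emph{driving family} and $[G] = \sum_i U_iU_i^*$ the \emph{bracket}.
\end{definition}

A block is self-adjoint and orthogonal to $P$, and $\norm{G}_2^2 = \tau^e([G])$.

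\begin{lemma} \label{lem:rotation}
Let $A_0 \subseteq \dots \subseteq A_n$ be algebras. Let $\sigma_i \in A_i$ be semicircular and free from $A_{i-1}$, and let $U_i \in A_{i-1}^e$ be real. Suppose that $R = 1 - \sum_i U_iU_i^*$ is positive and invertible, and let $\sigma'$ be a semicircular variable free from $A_n$. Then
\[
s = \sum_i U_i \# \sigma_i + R^{1/2} \# \sigma'
\]
is semicircular and free from $A_0$.

If $A_i = A_{i-1} \vee \sigma_i$ for all $i$, then $s$ is part of a semicircular $(n+1)$-tuple which is free from $A_0$ and generates $A_n \vee \sigma'$ together with $A_0$.
\end{lemma}

\begin{proof}
Let $R_i = 1 - \sum_{l \leq i} U_lU_l^*$ and $s_n = \sigma'$. Suppose that $s_i$ is semicircular and free from $A_i$. Then $(\sigma_i,s_i)$ is a semicircular pair free from $A_{i-1}$. The row $\rho = R_{i-1}^{-1/2}(U_i, R_i^{1/2})$ is real, has entries in $A_{i-1}^e$, and satisfies $\rho\rho^* = 1$. By Lemma \ref{lem:semi}, $s_{i-1} = \rho \# (\sigma_i,s_i)$ is semicircular and free from $A_{i-1}$, and
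\[
R_{i-1}^{1/2} \# s_{i-1} = U_i \# \sigma_i + R_i^{1/2} \# s_i.
\]
Summing these identities gives $s_0 = s$.

For the second claim, let $a = R_i^{-1/2}U_i$ and $\rho' = (1+a^*a)^{-1/2}(1, -a^*)$. The rows $\rho$ and $\rho'$ form a real co-isometry in the finite algebra $M_2(A_{i-1}^e)$, hence a unitary. So $(s_{i-1}, \rho' \# (\sigma_i,s_i))$ is a semicircular pair free from $A_{i-1}$, and it generates the same algebra over $A_{i-1}$ as $(\sigma_i,s_i)$. The claim follows by downward induction.
\end{proof}

\subsection{A Block from a Single Scale}

\begin{definition}
A \emph{decomposition of $X$ with accuracy $\eta$} is a quadruple $(P,Z,T,\sigma)$. Here $B \subseteq P \subseteq \tM$, the $m$-tuple $Z$ is self-adjoint and lies in $P$, the $m$-tuple $\sigma$ in $\tM$ is semicircular and free from $P$, and
\[
0 < T < \eta, \qquad \norm{X - Z - T^{1/2} Q_P \# \sigma}_2 < \eta T^{1/2}, \qquad \text{where } Q_P = E_{P^e} Q.
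\]
\end{definition}

\begin{observation} \label{obs:dense}
Let $P$ range over algebras containing $B$ and a self-adjoint tuple $Z$. As $\norm{X - Z}_2 \to 0$, we have $\norm{a - E_Pa}_2 \to 0$ for every $a \in M$, uniformly in $P$. Indeed, words in $B$ and the unitaries $e^{irX_j}$ span a dense subspace of $L^2(M)$. It follows that $\norm{Q - Q_P}_2 \to 0$. This applies in particular to decompositions whose accuracy tends to zero.
\end{observation}

In the next proposition, it is essential that $C$ depends neither on the scale nor on $\Xi$.

\begin{proposition} \label{prop:block}
For every $\delta \in (0,1)$ there is $C \geq 1$ with the following property. Let $\Xi \in \tM^e$ be self-adjoint with $\tau^e(\Xi) = 0$, and let $\eta$ be sufficiently small, depending on $\delta$ and $\Xi$. Let $(P,Z,T,\sigma)$ be a decomposition with accuracy $\eta$, and let $(\omega_i)_{i \geq 1}$ be a semicircular family in $\tM$ free from $P \vee \sigma$. Then there is a block $G$ over $P$ such that
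\begin{equation} \label{eq:block}
\tau^e([G]) = 1, \qquad [G] \leq C, \qquad \dist(G,M) < \delta,
\end{equation}
and $\tau^e([G]\,\Xi) < 1$. Its driving family is a scalar orthogonal transformation of $(\sigma,\omega_1,\dots,\omega_r)$ for some $r$.
\end{proposition}

\begin{proof}
Let $c$ be as in Lemma \ref{lem:lower}, and put $\delta_1 = c\delta/64$.

\emph{Step 1: Choice of a word.} Let $K \geq 1$ and $L = \lceil K/T \rceil$, so that $K \leq LT \leq K+1$. Adjoin a semicircular tuple $\sigma''$ free from $\tM$. Put $x = Z + T^{1/2}Q_P\#\sigma$ and $x' = x + L^{-1/2}Q_P\#\sigma''$, and define
\[
F = w(X) - E_{\tM}\, w(X + L^{-1/2}Q\#\sigma'') \in M, \qquad \widehat F = w(x) - E_{\tM}\, w(x') \in P \vee \sigma.
\]
Lemma \ref{lem:upper} gives
\[
\av{F - \widehat F} \leq 2(K+1)^{1/2}\eta + \norm{Q - Q_P}_2.
\]
The tuple $x'$ has the same joint law with $P$ as $Z + (T + 1/L)^{1/2}Q_P\#\sigma$. So the same lemma gives
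\[
\av{E_P\widehat F} \leq (Lm)^{1/2}\bigl((T+1/L)^{1/2} - T^{1/2}\bigr) \leq \tfrac12 (m/K)^{1/2}.
\]
It also gives $\EE\norm{T^{1/2}\partial_j w(y)}_4^4 \leq C_0(K+1)^2$ for $y = x$ and $y = x'$.

If $\eta$ is small, then $L$ is large, so $\av{F} \geq c$. Since $\norm{F} \leq 2$, we have $\norm{F}_2 \geq c/2$ with probability at least $3c^2/16$. Choose $K$ large, then $C_1$ large, and then $\eta$ small. By Markov's inequality, there is a word $w$ for which
\[
\norm{F}_2 \geq c/2, \qquad \norm{F - \widehat F}_2 < \delta_1, \qquad \norm{E_P\widehat F}_2 < \delta_1,
\]
and for which each entry of the row $U = T^{1/2}(\partial w(x) - \partial w(x'))Q_P$ has $L^4$ norm at most $C_1$. The constants $K$ and $C_1$ depend only on $\delta$, $c$, and $m$. Fix this word.

\emph{Step 2: Martingale expansion.} This step is a discrete form of the martingale representation in \cite{BS98}. Using $(n-1)m$ of the variables $\omega_i$ and an orthogonal matrix, write $\sigma = n^{-1/2}\sum_{i=1}^n \sigma^{(i)}$. Here the $m$-tuples $\sigma^{(i)}$ together form a semicircular family free from $P$. Let $A_i = P \vee \sigma^{(1)} \vee \dots \vee \sigma^{(i)}$.

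Let $y$ be $x$ or $x'$, and let $y_i = y - (T/n)^{1/2}Q_P\#\sigma^{(i)}$. Then $y_i$ does not involve $\sigma^{(i)}$, and
\[
w(y) = w(y_i) + (T/n)^{1/2}(\partial w(y_i)Q_P)\#\sigma^{(i)} + O(1/n).
\]
Also $\partial w(y_i) = \partial w(y) + O(n^{-1/2})$. These errors are in operator norm, with constants independent of $i$ and $n$. The operator $E_{A_i} - E_{A_{i-1}}$ annihilates $w(y_i)$. So Lemma \ref{lem:semi}(3) gives, in $L^2$,
\[
(E_{A_i} - E_{A_{i-1}})\widehat F = n^{-1/2}U_i\#\sigma^{(i)} + O(1/n), \qquad U_i = E_{A_{i-1}^e}U.
\]
The errors are martingale differences, hence orthogonal. For large $n$ we obtain
\[
\norm[\Big]{F - n^{-1/2}\sum_i U_i\#\sigma^{(i)}}_2 < 3\delta_1.
\]
All entries of the $U_i$ have $L^4$ norm at most $C_1$.

\emph{Step 3: Truncation.} After multiplying by the imaginary unit if necessary, we have $\norm{\re F}_2 \geq c/4$. Taking real parts replaces $U_i$ by $(U_i + JU_i)/2$, which has the same $L^4$ bound. Now replace each entry $u$ by $u\,1_{[0,\lambda]}(|u|)$. This changes the sum by at most $m^{1/2}C_1^2/\lambda$ in $L^2$, and we choose $\lambda$ so that this number equals $\delta_1$.

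The result is a block $G_0$ with $[G_0] \leq m\lambda^2$ and $\norm{G_0 - \re F}_2 < 4\delta_1$. In particular, $\norm{G_0}_2 \geq c/8$. Dividing by $\norm{G_0}_2$, we obtain a block $G_1$ and an element $F_1 \in M$ with
\[
\tau^e([G_1]) = 1, \qquad [G_1] \leq C, \qquad \norm{F_1} \leq C, \qquad \norm{G_1 - F_1}_2 < \delta/2.
\]
The constant $C$ depends only on $\delta$, $c$, and $m$.

\emph{Step 4: Conjugation.} Let a unitary $a \in M$ act on $L^2(\tM^e)$ by conjugation with $a \otimes a^*$. This is the tensor square of the conjugation action on $L^2(\tM)$. We claim that its only invariant vectors are scalars.

An invariant vector is a Hilbert--Schmidt intertwiner. It therefore suffices to show that a finite-dimensional invariant subspace of $L^2(\tM)$ consists of scalars. The unitaries of a unital copy of $M_k(\C)$ in $M$ act trivially on such a subspace once $k$ exceeds its dimension. These unitaries are $\norm{\cdot}_2$-dense in the unitary group of $M$. So the subspace consists of $M$-central vectors. These are scalars, because $M$ is a $\mathrm{II}_1$ factor and $L^2(\tM) \ominus L^2(M)$ is a multiple of the coarse bimodule. This proves the claim.

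It follows that some finite convex combination of conjugates of $\Xi$ has $L^2$ norm less than $1/(2C)$. Thus there is a finite set of unitaries in $M$, depending only on $\Xi$ and $C$, which contains an element $a$ with
\[
\tau^e\bigl((a \otimes a^*)[G_1](a \otimes a^*)^*\,\Xi\bigr) < 1/2.
\]
By Observation \ref{obs:dense} and polar decomposition, there is a unitary $a' \in P$ with $\norm{a - a'}_2$ as small as we wish, provided that $\eta$ is small. Let $G = a'G_1a'^*$. This is a block with bracket $(a' \otimes a'^*)[G_1](a' \otimes a'^*)^*$, and
\[
\norm{G - aF_1a^*}_2 < \delta/2 + 2C\norm{a-a'}_2.
\]
So $G$ has all the required properties when $\eta$ is small.
\end{proof}

\subsection{Summing over Scales}

\begin{definition}
A \emph{$(C,\delta)$-chain of length $d$} consists of algebras $P_1 \subseteq \dots \subseteq P_{d+1} \subseteq \tM$ and blocks $G_1,\dots,G_d$. We require that $G_k$ is a block over $P_k$ with driving family in $P_{k+1}$, that it satisfies \eqref{eq:block}, and that
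\[
\norm{\Xi_k}_2^2 < (C^2+2)k \quad \text{for } 1 \leq k \leq d, \qquad \text{where } \Xi_k = \sum_{l \leq k}([G_l] - 1).
\]
The chain is \emph{tight} if each $P_{k+1}$ is generated by $P_k$ and the driving family of $G_k$.
\end{definition}

Chains are extended by applying Proposition \ref{prop:block} with $\Xi = \Xi_k$. The resulting block satisfies
\begin{equation} \label{eq:extend}
\norm{\Xi_k + [G] - 1}_2^2 < \norm{\Xi_k}_2^2 + 2 + C^2.
\end{equation}

\begin{proposition} \label{prop:sum}
Given $C$ and $\delta$, the following holds for sufficiently large $d$. For every $(C,\delta)$-chain of length $d$ and every semicircular variable $\sigma' \in \tM$ free from $P_{d+1}$, there is a semicircular variable $s \in P_{d+1} \vee \sigma'$, free from $P_1$, with $\dist(s,M) < 3\delta$.

If the chain is tight and has $n$ driving variables in total, then $s$ is part of a semicircular $(n+1)$-tuple which is free from $P_1$ and generates $P_{d+1} \vee \sigma'$ together with $P_1$.
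\end{proposition}

\begin{proof}
Changing the sign of a block does not change its bracket. By averaging over signs, we may assume that $H = d^{-1/2}\sum_k G_k$ satisfies $\dist(H,M) < \delta$.

We cut down the blocks so that their total bracket stays below $1 + \epsilon$, where $\epsilon = \delta^2$. Assume $C/d \leq \epsilon/4$, and define
\[
R_0 = 1+\epsilon, \qquad p_k = 1_{[\epsilon/2,\infty)}(R_{k-1}), \qquad R_k = R_{k-1} - d^{-1}p_k[G_k]p_k.
\]
Then $p_k$ is a real projection in $P_k^e$. Since $R_k \geq R_{k-1} - (\epsilon/4)p_k$, induction gives $R_k \geq \epsilon/4$.

Let $r_k = \norm{R_k - (1 + \epsilon - k/d)}_2$. Chebyshev's inequality gives $\norm{1-p_k}_2 \leq 2r_{k-1}/\epsilon$. Hence
\[
r_k \leq \frac{\norm{\Xi_k}_2}{d} + \frac{2C}{d}\sum_{l \leq k}\norm{1-p_l}_2 \leq \Bigl(\frac{C^2+2}{d}\Bigr)^{1/2} + \frac{4C}{\epsilon d}\sum_{l<k} r_l.
\]
By Gronwall's inequality, $r := \max_k r_k \leq e^{4C/\epsilon}((C^2+2)/d)^{1/2}$. This tends to zero as $d \to \infty$.

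Multiply every coefficient of $G_k$ on the left by $p_k$, and let $H'$ be the resulting modification of $H$. By orthogonality,
\[
\norm{H - H'}_2^2 = \frac1d\sum_k \tau^e((1-p_k)[G_k]) \leq C(2r/\epsilon)^2.
\]
Lemma \ref{lem:rotation}, including its second claim in the tight case, applies to
\[
s = (1+\epsilon)^{-1/2}\bigl(H' + R_d^{1/2}\#\sigma'\bigr).
\]
Finally, $\norm{R_d^{1/2}\#\sigma'}_2^2 = \tau^e(R_d) \leq \delta^2 + r$. Thus $\dist(s,M) < 3\delta$ for large $d$.
\end{proof}

\section{Embedding and Conditional Transport} \label{sec:transport}

\subsection{Noisy Observations}

Let $M = B \vee X$. Realize $\tM$ as the algebra generated by $M$ and free Brownian motions $(S_j(t))_{j \geq 1}$, free from each other and from $M$. Put $X_j = 0$ for $j > m$ and $Y_j(t) = X_j + S_j(t)$. The symbols $Y(t)$ and $S(t)$ denote the first $m$ coordinates. For $n \geq m$ and $t > 0$, let
\[
N_{n,t} = B \vee \{Y_j(r) : j \leq n,\ r \geq t\}.
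\]
An algebra or tuple is \emph{observable} if it is contained in some $N_{n,t}$. At any finite stage of a construction, the unused coordinates supply infinitely many observable semicircular variables, free from $M$ and from all coordinates used so far. We call these variables \emph{fresh}.

\begin{definition}
A real projection $Q \in M_m(M^e)$ is \emph{admissible} if the following holds along some sequence $u \to 0$. There are $m \times m$ matrices $V_u$ over $L^2((M \vee S(u))^e)$, with divergences $\zeta_u \in L^2(M \vee S(u))^m$ at $Y(u)$ over $B$, such that
\[
\norm{V_u - Q}_2 \to 0, \qquad u^{1/2}\norm{\zeta_u}_2 \to 0.
\]
\end{definition}

Charlesworth and Nelson \cite[\S 2]{CN21} showed that the closure of the set of columns in $L^2(M^e)^m$ having a divergence at $X$ over $B$ is an $M^e$-module. Its dimension is the \emph{free Stein dimension}, which we denote by $\delta_{\mathrm{St}}(X|B)$. Their vectors are the adjoints of ours, so in our convention this is a right module.

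\begin{lemma} \label{lem:admissible} ~
\begin{enumerate}[(1)]
\item If $\chi^*(X|B) > -\infty$, then the identity matrix is admissible.
\item There is always an admissible $Q$ with $\Tr Q = \delta_{\mathrm{St}}(X|B)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The function $\Phi^*(Y(u)|B)$ is integrable near $0$. Hence $\liminf_{u \to 0} u\,\Phi^*(Y(u)|B) = 0$.

(2) The module above equals $QL^2(M^e)^m$ for a projection $Q$. If $V$ has divergence $\zeta$, then $JV$ has divergence $\zeta^*$, so $Q$ is real. Choose matrices $V^{(k)} \to Q$ with divergences $\zeta^{(k)}$ at $X$. By Lemma \ref{lem:div}(1), these are also divergences at $Y(u)$ for every $u$. Now choose $u_k \to 0$ with $u_k^{1/2}\norm{\zeta^{(k)}}_2 \to 0$.
\end{proof}

\begin{lemma} \label{lem:decomposition}
Suppose that $Q$ is admissible. For every observable $N$ and every $\eta > 0$, there is a decomposition $(P,Z,T,\widehat\sigma)$ with accuracy $\eta$ such that $N \subseteq P$ and $P \vee \widehat\sigma$ is observable.
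\end{lemma}

\begin{proof}
We may assume $N = N_{n,t}$. Let $\epsilon > 0$. Choose a real matrix $A$ over $B\ip{x} \otimes B\ip{x}^{\mathrm{op}}$ with $\norm{A(X) - Q}_2 < \epsilon^2$. Let $u < t$ belong to the sequence in the definition of admissibility, and write $Y$, $V$, $\zeta$ for $Y(u)$, $V_u$, $\zeta_u$. Take fresh $m$-tuples $\sigma$ and $\sigma'$, and put
\[
T = u/\epsilon^2, \qquad Z = Y - T^{1/2}\bigl(A(Y)\#\sigma + \epsilon\sigma'\bigr), \qquad P = N \vee Z.
\]
We will show that for small $u$, the tuple $\sigma$ has a score over $P$ within distance less than $\epsilon$ of $\sigma$.

Write $Y(t) = Y + (t-u)^{1/2}\sigma''$. We have $N = B \vee Y(t) \vee R$, where $R$ is generated by the increments of $S$ after time $t$ and the variables $Y_j(r)$ with $m < j \leq n$ and $r \geq t$. The five families $M \vee S(u)$, $R$, $\sigma$, $\sigma'$, $\sigma''$ are free.

Let $p = p(\sigma,Z,Y(t))$ be a polynomial with coefficients in $B \vee R$. Let $D_1$, $D_2$, $D_3$ be its rows of difference quotients with respect to its three arguments. Let $H$ be the Jacobian matrix of $y \mapsto A(y)\#\sigma$ at $Y$; its norm stays bounded as $u \to 0$. Regard $p$ as a polynomial in $(Y,\sigma,\sigma',\sigma'')$. Integration by parts in $\sigma$ and in $Y$, justified by Lemma \ref{lem:div}, gives
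\begin{align*}
\tau(\sigma_l\, p) &= \tau^e\bigl(D_1 - T^{1/2}D_2A(Y)\bigr)_l, \\
\tau(\zeta_l\, p) &= \tau^e\bigl(D_2(1 - T^{1/2}H)V + D_3V\bigr)_l.
\end{align*}
Here the subscript $l$ selects an entry of the row. With $V' = V - A(Y) - T^{1/2}HV$, we obtain
\[
\tau\bigl((\sigma_l + T^{1/2}\zeta_l)p\bigr) = \tau^e(D_1)_l + T^{1/2}\tau^e(D_2V')_l + T^{1/2}\tau^e(D_3V)_l.
\]
The difference quotients of $p$ in $\sigma'$ and $\sigma''$ are $-\epsilon T^{1/2}D_2$ and $(t-u)^{1/2}D_3$. The matrices $V$ and $V'$ involve neither $\sigma'$ nor $\sigma''$. By Lemma \ref{lem:div}(2), the last two terms therefore equal $\tau(\zeta_l'p)$ and $\tau(\zeta_l''p)$, where $\zeta'$ and $\zeta''$ do not depend on $p$ and
\[
\norm{\zeta'}_2 = \norm{V'}_2/\epsilon, \qquad \norm{\zeta''}_2 = (T/(t-u))^{1/2}\norm{V}_2.
\]
Hence $\sigma + T^{1/2}\zeta - \zeta' - \zeta''$ is a score for $\sigma$ over $P$. As $u \to 0$, both $T^{1/2}\zeta$ and $\zeta''$ tend to zero, while $\norm{\zeta'}_2 \to \norm{Q - A(X)}_2/\epsilon < \epsilon$. This proves the assertion about the score.

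Apply Lemma \ref{lem:innovation} to $\sigma$ over $P$, using unused coordinates for the noise. We obtain an observable semicircular tuple $\widehat\sigma$, free from $P$, with $\norm{\sigma - \widehat\sigma}_2 < \epsilon$. For small $u$ we also have $T < \epsilon$ and
\[
\norm{X - Z - T^{1/2}Q\#\sigma}_2 \leq (2m^{1/2}\epsilon + \epsilon^2)\,T^{1/2}.
\]

It remains to show that $\norm{Q\#\sigma - Q_P\#\widehat\sigma}_2 \to 0$ as $\epsilon \to 0$. For any fixed matrix $A_0$ of algebraic tensors over $M$, this norm is at most
\[
2\norm{Q - A_0}_2 + \norm{A_0\#\sigma - (E_{P^e}A_0)\#\widehat\sigma}_2.
\]
The second term tends to zero by Observation \ref{obs:dense}, since $A_0$ involves finitely many bounded operators. The first term can be made arbitrarily small.
\end{proof}

\begin{proposition} \label{prop:simulation}
Suppose that Assumption \ref{ass:main} holds with $Q$ admissible. For every observable $N$ and every $\delta \in (0,1)$, there is an observable semicircular variable $s$, free from $N$, with $\dist(s,M) < 3\delta$.
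\end{proposition}

\begin{proof}
Take $C$ from Proposition \ref{prop:block} and $d$ from Proposition \ref{prop:sum}. Start with the chain of length $0$ given by $P_1 = N$. Given an observable chain of length $k$, use Lemma \ref{lem:decomposition} to enlarge $P_{k+1}$ to the algebra of a sufficiently accurate decomposition. Apply Proposition \ref{prop:block} with $\Xi = \Xi_k$ and fresh $\omega_i$. By \eqref{eq:extend}, this gives an observable chain of length $k+1$. After $d$ steps, apply Proposition \ref{prop:sum} with a fresh $\sigma'$.
\end{proof}

\subsection{Removing the Noise}

\begin{theorem} \label{thm:embedding}
Let $M = B \vee X$ be a $\mathrm{II}_1$ factor. Suppose that $\chi^*(X|B) > -\infty$ or $\delta_{\mathrm{St}}(X|B) > 1$. Let $\mathcal{A} \subseteq N_{n,t}$ and $\mathcal{Y} \subseteq M$ be finite sets, and let $\epsilon > 0$. Then there is an embedding $\pi: N_{n,t} \to M$, equal to the identity on $B$, such that
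\begin{equation} \label{eq:distances}
\bigl| \norm{\pi(a) - y}_2 - \norm{a - y}_2 \bigr| \leq \epsilon \qquad \text{for } a \in \mathcal{A},\ y \in \mathcal{Y}.
\end{equation}
In particular, the inclusion of $B$ extends to an embedding $B * L(\F_\infty) \to M$.
\end{theorem}

\begin{proof}
By Lemma \ref{lem:admissible}, Proposition \ref{prop:simulation} applies. We first construct an embedding $\rho$ of $N_{n,t}$ into an observable algebra which fixes $B$, satisfies \eqref{eq:distances}, and has $\dist(\rho(a),M) \leq \epsilon$ for $a \in \mathcal{A}$.

Approximate each $a \in \mathcal{A}$ within $\epsilon/2$ in $L^2$ by a polynomial in $B$ and finitely many variables $Y_j(r_i)$, with $j \leq n$ and $r_i \geq t$. Let $u < t$ and $P = B \vee \{Y_j(u) : j \leq n\}$. By Observation \ref{obs:dense}, we have $\dist(y,P) \leq \epsilon/2$ for $y \in \mathcal{Y}$ when $u$ is small.

We can write $N_{n,u} = P * \Ws(\omega_1,\omega_2,\dots)$ for a semicircular family $(\omega_l)$, in such a way that the finitely many increments $S_j(r_i) - S_j(u)$ are linear combinations of $\omega_1,\dots,\omega_q$. Apply Proposition \ref{prop:simulation} $q$ times. This gives an observable semicircular family $s_1,\dots,s_q$, free from $P$, whose members are as close to $M$ as we like. Complete it to an infinite family using one unused coordinate. Define $\rho$ to be the identity on $P$ and to send $\omega_l$ to $s_l$.

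Since $\rho$ fixes $E_Py$, it satisfies \eqref{eq:distances}. If the $s_l$ are close enough to $M$, then $\dist(\rho(Y_j(r_i)),M) \leq 2u^{1/2}$. The polynomials and the operator norms of their arguments do not depend on $u$. Hence $\dist(\rho(a),M) \leq \epsilon$ for small $u$, as required.

Now we iterate. Let $\mathcal{A} \subseteq \mathcal{A}_1 \subseteq \mathcal{A}_2 \subseteq \cdots$ be finite sets with $\norm{\cdot}_2$-dense union in $N_{n,t}$. Let $\pi_0$ be the inclusion of $N_{n,t}$ in $\tM$. Given an embedding $\pi_{k-1}$ with observable range, construct $\rho_k$ as above for the sets
\[
\pi_{k-1}(\mathcal{A}_k) \qquad \text{and} \qquad \mathcal{Y} \cup E_M\pi_{k-1}(\mathcal{A}_k),
\]
with tolerance $2^{-k}\epsilon$. Put $\pi_k = \rho_k \circ \pi_{k-1}$.

For $a \in \mathcal{A}_k$, we have $\dist(\pi_k(a),M) \leq 2^{-k}\epsilon$. Applying \eqref{eq:distances} for $\rho_{k+1}$ with $y = E_M\pi_k(a)$ gives
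\[
\norm{\pi_{k+1}(a) - \pi_k(a)}_2 \leq 3 \cdot 2^{-k}\epsilon.
\]
Thus $\pi_k$ converges pointwise in $\norm{\cdot}_2$. The limit $\pi$ is a trace-preserving $*$-homomorphism with range in $M$, and it fixes $B$. Summing the tolerances gives \eqref{eq:distances}.

For the last claim, note that $N_{n,t}$ contains an infinite semicircular family free from $B$.
\end{proof}

\begin{theorem} \label{thm:transport}
Let $M = B \vee X$ be a $\mathrm{II}_1$ factor with $\chi^*(X|B) > -\infty$. Then there is a semicircular $m$-tuple $s$ in $M$, free from $B$, such that
\[
\norm{s - X}_2^2 \leq \norm{X}_2^2 + m\log 2\pi - 2\chi^*(X|B).
\]
\end{theorem}

\begin{proof}
Apply Lemma \ref{lem:innovation} to $X$ over $B$, with a fresh $\sigma'$. The tuples $s_t$ are observable. As $t \to 0$, they converge in $L^2$ to $X - v$, where $v = \int v_t\,d\nu(t)$. By Jensen's inequality, $\norm{v}_2^2 \leq \mathcal{H}(X|B)$.

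If this inequality is strict, choose $t$ with $\norm{s_t - X}_2^2 < \mathcal{H}(X|B)$. Then take $s = \pi(s_t)$, where $\pi$ is given by Theorem \ref{thm:embedding} with a small $\epsilon$.

If equality holds, then $v_t = v$ for almost every $t$. But $v_t$ lies in $M \vee \{S(r) : r \leq t\}$, and these algebras decrease to $M$ as $t \to 0$. So $v$ lies in $M$, and we take $s = X - v$.
\end{proof}

\section{Free Absorption} \label{sec:absorption}

We say that $X$ has \emph{analytic conjugate variables} over $B$ if it has a score of the form $f(X)$, where each $f_j$ is a series of monomials $b_0x_{i_1}b_1 \cdots x_{i_k}b_k$ in $B\ip{x}$. We require the sum of the numbers $\norm{b_0} \cdots \norm{b_k}R^k$ over these monomials to be finite for some $R > \norm{X}_\infty$. We may take $f$ formally self-adjoint.

\begin{theorem} \label{thm:absorption}
Let $M = B \vee X$ be a $\mathrm{II}_1$ factor, and suppose that $X$ has analytic conjugate variables over $B$. Then there is an isomorphism $M \to M * L(\F_\infty)$ which is the identity on $B$.
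\end{theorem}

Throughout this section we assume these hypotheses and take $Q$ to be the identity. The decompositions of $X$ will now come from automorphisms, which allows us to build tight chains.

\subsection{A Trace-Preserving Flow}

The following construction goes back to \cite{Voi02,Shl09}; see also \cite[\S 2]{Shl26}.

\begin{lemma} \label{lem:flow}
Let $\sigma$ be a semicircular $m$-tuple free from $M$. For small $t$, there are automorphisms $\alpha_t$ of $M \vee \sigma$, fixing $B$, such that $\alpha_t(X) = X + t\sigma + O(t^2)$ and $\alpha_t(\sigma) = \sigma + O(t)$ in operator norm.
\end{lemma}

\begin{proof}
The equation $\dot x = y$, $\dot y = -f(x)$ with initial value $(X,\sigma)$ has a self-adjoint norm-analytic solution $(x_t,y_t)$ for small $t$. Let $D$ be the formal derivation with $D|_B = 0$, $Dx = y$, and $Dy = -f(x)$. For a monomial $q$, integration by parts gives
\[
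\tau(Dq(X,\sigma)) = \sum_j \tau^e\bigl((\partial_{y_j}\mathcal{D}_{x_j}q - \partial_{x_j}\mathcal{D}_{y_j}q)(X,\sigma)\bigr),
\]
where $\mathcal{D}$ denotes the cyclic derivative. Both terms sum, over pairs of occurrences of $x_j$ and $y_j$ in the cyclic word $q$, the product of the traces of the two remaining arcs. So they cancel.

For a polynomial $p$, each $D^kp$ is a series which converges absolutely at a radius greater than $\norm{X}_\infty$ in $x$ and has bounded degree in $y$. Hence $\tau(D^kp(X,\sigma)) = 0$ for $k \geq 1$. These numbers are the derivatives at $0$ of the analytic function $\tau(p(x_t,y_t))$, which is therefore constant. So $(X,\sigma) \mapsto (x_t,y_t)$ defines an embedding $\alpha_t$ over $B$. Solving the equation backward shows that $\alpha_t$ is surjective.
\end{proof}

\subsection{Proof of Absorption}

Write $\tM = M * \Ws(\omega_1,\omega_2,\dots)$ for a semicircular family $(\omega_i)$, and let $M_n = M \vee \omega_1 \vee \dots \vee \omega_n$. Let $\mathcal{K}_n$ be the group of automorphisms of $\tM$ which map $M_n$ onto itself and fix $B$ and all $\omega_i$ with $i > n$. These groups increase with $n$.

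\begin{lemma} \label{lem:onevariable}
Let $\mathcal{A} \subseteq M_n$ be finite and $\delta \in (0,1)$. There are $n' > n$ and $\beta \in \mathcal{K}_{n'}$ such that $\norm{\beta(a) - a}_2 < \delta$ for $a \in \mathcal{A}$ and $\dist(\beta(\omega_{n+1}),M) < 3\delta$.
\end{lemma}

\begin{proof}
Take $C$ and $d$ from Propositions \ref{prop:block} and \ref{prop:sum}. For $k = 0,\dots,d$, we construct a tight $(C,\delta)$-chain of length $k$ with $n_k - n$ driving variables, such that
\[
P_1 = \gamma_k(M_n), \qquad P_{k+1} = M_{n_k}.
\]
Here $\gamma_k \in \mathcal{K}_{n_k}$ will move each element of $\mathcal{A}$ by less than $\delta$. We start with $n_0 = n$ and $\gamma_0 = \mathrm{id}$.

Given the chain of length $k$, let $\sigma = (\omega_{n_k+1},\dots,\omega_{n_k+m})$. Extend the automorphisms $\alpha_t$ of Lemma \ref{lem:flow} to $\tM$ by fixing the other $\omega_i$. Then $\alpha_t^{-1} \to \mathrm{id}$ pointwise in $\norm{\cdot}_2$ as $t \to 0$. For $t > 0$,
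\[
\bigl(\alpha_t^{-1}(M_{n_k}),\ \alpha_t^{-1}(X),\ t^2,\ \alpha_t^{-1}(\sigma)\bigr)
\]
is a decomposition of $X$ with accuracy $O(t)$. Apply Proposition \ref{prop:block} to it, with $\Xi = \Xi_k$ and the variables $\omega_i$ for $i > n_k + m$. Append the resulting block to the image of the old chain under $\alpha_t^{-1}$.

The old blocks and the old $\Xi_l$ move by $o(1)$ as $t \to 0$. Their strict inequalities hold with margins independent of $t$. Together with \eqref{eq:extend}, this shows that we obtain a tight chain of length $k+1$ for small $t$. Since $\alpha_t$ preserves $M_{n_k+m}$, the last algebra of this chain has the form $M_{n_{k+1}}$. We set $\gamma_{k+1} = \alpha_t^{-1}\gamma_k$, which still moves $\mathcal{A}$ by less than $\delta$ for small $t$.

Finally, put $n' = n_d + 1$ and apply Proposition \ref{prop:sum} with $\sigma' = \omega_{n'}$. It gives
\[
M_{n'} = \gamma_d(M_n) * \Ws(s_1,\dots,s_{n'-n})
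\]
for a semicircular family with $\dist(s_1,M) < 3\delta$. Define $\beta \in \mathcal{K}_{n'}$ by $\beta|_{M_n} = \gamma_d|_{M_n}$ and $\beta(\omega_{n+i}) = s_i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:absorption}]
We use the following criterion \cite[Proposition 1.1]{Shl26}, which is proved by a Baire category argument. Suppose that for each finite $\mathcal{A} \subseteq M$, each $z \in \tM$, and each $\epsilon > 0$, there is an automorphism $\alpha$ of $\tM$ fixing $B$ with
\[
\max_{a \in \mathcal{A}} \norm{\alpha(a) - a}_2 < \epsilon, \qquad \dist(z,\alpha(M)) < \epsilon.
\]
Then there is an isomorphism $M \to \tM$ fixing $B$.

By density, and after enlarging $\mathcal{A}$, we may assume that $z$ is a polynomial in $\mathcal{A}$ and $\omega_1,\dots,\omega_r$. Let $n_0 = 0$. Apply Lemma \ref{lem:onevariable} successively to obtain $\beta_i \in \mathcal{K}_{n_i}$ for $i = 1,\dots,r$, with $\beta_i(\omega_{n_{i-1}+1})$ close to $M$. We also require $\beta_i$ to nearly fix the images under $\beta_{i-1} \cdots \beta_1$ of $\mathcal{A}$ and of $\omega_{n_l+1}$ for $l < i-1$. Note that $\beta_1,\dots,\beta_{i-1}$ fix $\omega_{n_{i-1}+1}$.

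Let $\beta$ be $\beta_r \cdots \beta_1$, preceded by a permutation of the semicircular generators which sends $\omega_i$ to $\omega_{n_{i-1}+1}$ for $i \leq r$. Then $\beta$ nearly fixes $\mathcal{A}$ and sends $\omega_1,\dots,\omega_r$ close to $M$. With small enough tolerances, $\dist(\beta(z),M) < \epsilon$. So $\alpha = \beta^{-1}$ satisfies the criterion.
\end{proof}

\section{Applications} \label{sec:applications}

\subsection{Von Neumann's Problem}

Dabrowski \cite{Dab10} proved that $\Ws(X)$ is a factor when $m \geq 2$ and $\chi^*(X) > -\infty$. It is of type $\mathrm{II}_1$, because $X_1$ then has finite entropy and hence no atoms. Also, $\chi \leq \chi^*$ by \cite{BCG03}. Theorems \ref{thm:embedding} and \ref{thm:transport} therefore give the following.

\begin{corollary}
Let $m \geq 2$, and suppose that $X$ has finite microstates or non-microstates free entropy. Then $\Ws(X)$ contains $L(\F_\infty)$. It also contains a semicircular $m$-tuple $s$ with $\norm{s - X}_2^2 \leq \norm{X}_2^2 + m\log 2\pi - 2\chi^*(X)$.
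\end{corollary}

\begin{corollary} \label{cor:groups}
If $\Gamma$ is a finitely generated icc group with $\beta_1^{(2)}(\Gamma) > 0$, then $L(\Gamma)$ contains $L(\F_\infty)$. There are torsion groups satisfying these hypotheses.
\end{corollary}

\begin{proof}
For self-adjoint generators $X$ of $\C[\Gamma]$, we have $\delta_{\mathrm{St}}(X|\C) = \beta_1^{(2)}(\Gamma) - \beta_0^{(2)}(\Gamma) + 1$ by \cite[\S 5]{CN21}. This exceeds $1$, so Theorem \ref{thm:embedding} applies.

Osin \cite{Osi09} constructed finitely generated torsion groups with $\beta_1^{(2)} > 0$. In such a group, the elements with finite conjugacy class form an amenable normal subgroup, which must be finite by \cite{CG86}. The quotient by this subgroup is icc and has $\beta_1^{(2)} > 0$.
\end{proof}

\subsection{Triangular Transport}

\begin{corollary}
Suppose that $\Phi^*(X) < \infty$, and let $B_k = \Ws(X_1,\dots,X_k)$. There is a semicircular $m$-tuple $s$ such that $s_k \in B_k$ is free from $B_{k-1}$ and $\norm{s_k - X_k}_2^2 \leq \mathcal{H}(X_k|B_{k-1})$ for every $k$.
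\end{corollary}

\begin{proof}
For $k = 1$, use the monotone rearrangement and the one-variable Talagrand inequality \cite{BV01}. For $k \geq 2$, the tuple $(X_1,\dots,X_k)$ has finite Fisher information, so $B_k$ is a $\mathrm{II}_1$ factor. The $k$th conjugate variable of $X$ is a score for $X_k$ over $B_{k-1}$, so $\chi^*(X_k|B_{k-1}) > -\infty$. Now apply Theorem \ref{thm:transport}.
\end{proof}

\subsection{Non-convex Gibbs Laws and $q$-Gaussians}

\begin{corollary}
Let $2 \leq m < \infty$. Then $\Ws(X) \cong \Ws(X) * L(\F_\infty)$ in each of the following cases.
\begin{enumerate}[(1)]
\item For some non-commutative polynomial $V$, the tuple $X$ satisfies the Dyson--Schwinger equation $\tau(\mathcal{D}_jV(X)\,p(X)) = \tau \otimes \tau(\partial_jp(X))$ for all $j$ and $p$.
\item $X$ is a $q$-Gaussian $m$-tuple with $-1 < q < 1$.
\end{enumerate}
\end{corollary}

\begin{proof}
In (1), the conjugate variables are polynomials. In (2), Miyagawa and Speicher \cite{MS23} expanded them as power series whose coefficients are absolutely summable at every radius. In both cases the Fisher information is finite, so $\Ws(X)$ is a $\mathrm{II}_1$ factor, and Theorem \ref{thm:absorption} applies.
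\end{proof}

Case (1) requires neither convexity of $V$ nor uniqueness of the solution. It applies, for example, to the bounded solutions arising from the low-temperature matrix models of \cite{GMS22}.

\begin{thebibliography}{JNVWY}

\bibitem[Aus18]{Aus18} T. Austin, \emph{Measure concentration and the weak Pinsker property}, Publ. Math. IH\'ES 128 (2018).

\bibitem[Bal92]{Bal92} K. Ball, \emph{Markov chains, Riesz transforms and Lipschitz maps}, Geom. Funct. Anal. 2 (1992).

\bibitem[BCG03]{BCG03} P. Biane, M. Capitaine, and A. Guionnet, \emph{Large deviation bounds for matrix Brownian motion}, Invent. Math. 152 (2003).

\bibitem[BS98]{BS98} P. Biane and R. Speicher, \emph{Stochastic calculus with respect to free Brownian motion and analysis on Wigner space}, Probab. Theory Related Fields 112 (1998).

\bibitem[BV01]{BV01} P. Biane and D. Voiculescu, \emph{A free probability analogue of the Wasserstein metric on the trace-state space}, Geom. Funct. Anal. 11 (2001).

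\bibitem[CN21]{CN21} I. Charlesworth and B. Nelson, \emph{Free Stein irregularity and dimension}, J. Operator Theory 85 (2021); arXiv:1902.02379.

\bibitem[CG86]{CG86} J. Cheeger and M. Gromov, \emph{$L_2$-cohomology and group cohomology}, Topology 25 (1986).

\bibitem[Dab10]{Dab10} Y. Dabrowski, \emph{A note about proving non-$\Gamma$ under a finite non-microstates free Fisher information assumption}, J. Funct. Anal. 258 (2010).

\bibitem[Dab14]{Dab14} Y. Dabrowski, \emph{A free stochastic partial differential equation}, Ann. Inst. Henri Poincar\'e Probab. Stat. 50 (2014).

\bibitem[DGS21]{DGS21} Y. Dabrowski, A. Guionnet, and D. Shlyakhtenko, \emph{Free transport for convex potentials}, New Zealand J. Math. 52 (2021).

\bibitem[EMZ20]{EMZ20} R. Eldan, D. Mikulincer, and A. Zhai, \emph{The CLT in high dimensions: quantitative bounds via martingale embedding}, Ann. Probab. 48 (2020).

\bibitem[GL09]{GL09} D. Gaboriau and R. Lyons, \emph{A measurable-group-theoretic solution to von Neumann's problem}, Invent. Math. 177 (2009).

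\bibitem[GMS22]{GMS22} A. Guionnet and \'E. Maurel-Segala, \emph{Matrix models at low temperature}, arXiv:2210.05239.

\bibitem[GS14]{GS14} A. Guionnet and D. Shlyakhtenko, \emph{Free monotone transport}, Invent. Math. 197 (2014).

\bibitem[Ioa18]{Ioa18} A. Ioana, \emph{Rigidity for von Neumann algebras}, Proceedings of the ICM, Rio de Janeiro, 2018.

\bibitem[Jek22]{Jek22} D. Jekel, \emph{Conditional expectation, entropy, and transport for convex Gibbs laws in free probability}, Int. Math. Res. Not. (2022); arXiv:1906.10051.

\bibitem[Jek26]{Jek26} D. Jekel, \emph{On counterexamples to the unification of free entropy}, arXiv:2610.27243.

\bibitem[JNVWY]{JNVWY} Z. Ji, A. Natarajan, T. Vidick, J. Wright, and H. Yuen, \emph{$\mathrm{MIP}^* = \mathrm{RE}$}, arXiv:2001.04383.

\bibitem[Leh13]{Leh13} J. Lehec, \emph{Representation formula for the entropy and functional inequalities}, Ann. Inst. Henri Poincar\'e Probab. Stat. 49 (2013).

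\bibitem[MS23]{MS23} A. Miyagawa and R. Speicher, \emph{A dual and conjugate system for $q$-Gaussians for all $q$}, Adv. Math. 413 (2023).

\bibitem[NP08]{NP08} A. Naor and Y. Peres, \emph{Embeddings of discrete groups and the speed of random walks}, Int. Math. Res. Not. (2008).

\bibitem[OAI26a]{OAI26a} OpenAI, \emph{An isomorphism of the free group factors}, preprint, 2026, github.com/openai/math.

\bibitem[OAI26b]{OAI26b} OpenAI, \emph{A finite-entropy separation of microstates and nonmicrostates free entropy}, preprint, 2026, github.com/openai/math.

\bibitem[Orn70]{Orn70} D. Ornstein, \emph{Bernoulli shifts with the same entropy are isomorphic}, Adv. Math. 4 (1970).

\bibitem[Osi09]{Osi09} D. Osin, \emph{$L^2$-Betti numbers and non-unitarizable groups without free subgroups}, Int. Math. Res. Not. (2009).

\bibitem[PT11]{PT11} J. Peterson and A. Thom, \emph{Group cocycles and the ring of affiliated operators}, Invent. Math. 185 (2011).

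\bibitem[Sew20]{Sew20} B. Seward, \emph{Positive entropy actions of countable groups factor onto Bernoulli shifts}, J. Amer. Math. Soc. 33 (2020).

\bibitem[Shl99]{Shl99} D. Shlyakhtenko, \emph{$A$-valued semicircular systems}, J. Funct. Anal. 166 (1999).

\bibitem[Shl09]{Shl09} D. Shlyakhtenko, \emph{Lower estimates on microstates free entropy dimension}, Anal. PDE 2 (2009).

\bibitem[Shl26]{Shl26} D. Shlyakhtenko, \emph{On the isomorphism of semicircular algebras}, arXiv:2610.19590.

\bibitem[Sin64]{Sin64} Ya. G. Sinai, \emph{On a weak isomorphism of transformations with invariant measure}, Mat. Sb. 63 (1964).

\bibitem[Voi96]{Voi96} D. Voiculescu, \emph{The analogues of entropy and of Fisher's information measure in free probability theory III}, Geom. Funct. Anal. 6 (1996).

\bibitem[Voi98]{Voi98} D. Voiculescu, \emph{The analogues of entropy and of Fisher's information measure in free probability theory V}, Invent. Math. 132 (1998).

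\bibitem[Voi02]{Voi02} D. Voiculescu, \emph{Cyclomorphy}, Int. Math. Res. Not. (2002).

\end{thebibliography}

\end{document}
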